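\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ha}{\mathcal{H}^1}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Hardy Space Vorticity Strong Ill-Posedness and Non-Existence\\ for the 2d Incompressible Euler Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two dimensional Euler equation propagates $\nabla u\in L^p$ for $1<p<\infty$. At the two ends of this range, the natural spaces for the vorticity are $BMO$ and the Hardy space $\Ha$. Shikh Khalil recently proved strong ill-posedness in $BMO$. Here we settle the other end. We construct an arbitrarily small, compactly supported vorticity in $\Ha$ such that no solution satisfying the energy inequality has vorticity in $\Ha$, or even velocity in $BV_{loc}$, at any positive time. The datum can be taken in any Orlicz class weaker than $L\log L$, and this threshold is sharp. The loss of $\Ha$ regularity is also generic.
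\end{abstract}

\section{Introduction}

We consider the incompressible Euler equation in the plane:
\begin{equation}\label{Euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
The flow rearranges the vorticity, and the map $\omega\mapsto\nabla u$ is bounded on $L^p$ for $1<p<\infty$. Hence the regularity $\nabla u\in L^p$ persists, which is the basis of the existence theorem of DiPerna and Majda \cite{DM}. At $p=\infty$ and $p=1$ this map is unbounded, and one replaces $L^p$ by $BMO$ and by its predual, the Hardy space $\Ha$ \cite{FS}. Neither space is invariant under rearrangements, so the conservation laws do not tell us whether it is propagated. Shikh Khalil \cite{SK} recently proved strong ill-posedness in $BMO$. To our knowledge, the question for $\Ha$ has remained open. The purpose of this work is to show that $\Ha$ is lost instantly. We first review the related literature.

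\subsection{Brief overview of related works}

Below $L^p$, weak solutions were constructed by Delort \cite{De} for measure vorticity of one sign, and by Vecchi and Wu \cite{VW} for integrable vorticity; see also the book of Lions \cite{Li}. Hardy spaces entered this subject in the work of Evans and M\"uller \cite{EvM} on Delort's theorem. If the vorticity stays bounded in $\Ha$, then $\nabla u\in L^1$, and the transport theories of DiPerna and Lions \cite{DL} and Ambrosio \cite{Am} apply. For vorticity which is only integrable, one needs the theory of Bouchut and Crippa \cite{BoC,BBC}.

Uniqueness fails at this level of regularity. Convex integration gives non-unique solutions with vorticity in $\mathcal H^p$ for some $p<1$ (Buck and Modena \cite{BM}) and in $L^p$ for $p$ close to $1$ (Bru\`e, Colombo, and Kumar \cite{BCK}). Very recently, non-uniqueness in $L^p$ for every finite $p$ was obtained by Coiculescu \cite{Co} and Choi \cite{Ch}; see also Hou, Qin, Song, and Zhang \cite{HQSZ}. A non-existence theorem therefore has to exclude a whole class of solutions.

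Strong ill-posedness in borderline spaces goes back to Bourgain and Li \cite{BL} and Elgindi and Masmoudi \cite{EM}. Recent results include those of Bang and Cheskidov \cite{BC} in Lorentz spaces and of Ban, Guo, and Zhang \cite{BGZ} for velocity in $W^{3,1}$. These works and \cite{SK} concern spaces at the scaling of Lipschitz velocity. In contrast, $\Ha$ scales like a point vortex.

Our construction uses concentrated vortices, whose classical theory is due to Marchioro and Pulvirenti \cite{MP}. Zbarsky \cite{Zb} proved that three patches near a self-similarly expanding configuration of point vortices stay confined for all time; see also D\'avila, del Pino, Musso, and Parmeshwar \cite{DDMP}. Grotto and Pappalettera \cite{GP} used such configurations to make a point vortex burst. Three vortices can increase the $\Ha$ norm only by a bounded factor. We need arbitrarily many, in configurations for which no stability is available.

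\subsection{Main result}\label{SubMain}

By an \emph{admissible solution} with initial vorticity $\omega_0\in\Ha$ we mean a divergence free $u\in C_w([0,\infty);L^2)$ which solves $\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=0$ in distributions, with $u(0)=K*\omega_0$ and $|u(t)|_{L^2}\le|u(0)|_{L^2}$ for all $t$. Such solutions exist \cite{VW,Li}. They include the limits of smooth solutions with mollified data and the vanishing viscosity limits. We write $|\nabla u|(O)\in[0,\infty]$ for the total variation of $u$ in an open set $O$.

\vskip0.2cm
\noindent\textbf{Main Result Statement:}

\begin{theorem*}[Strong ill-posedness and non-existence in $\Ha$]
Let $0<\delta<1$, and let $\Lambda:[0,\infty)\to[0,\infty)$ be nondecreasing with $\Lambda(s)=o(\log s)$ as $s\to\infty$. Consider the conditions
\begin{equation}\label{small}
\supp\omega_0\subset B_\delta,\qquad |\omega_0|_{\Ha}+\int|\omega_0|\,\Lambda(|\omega_0|)\,dx\le\delta.
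\end{equation}
\begin{enumerate}
\item[(i)] There is a smooth $\omega_0$ satisfying \eqref{small} whose smooth solution obeys
\[
|\nabla u(t)|_{L^1(B_\delta)}\ge1/\delta\qquad\text{for all }\ \delta\le t\le1/\delta.
\]
\item[(ii)] There is $\omega_0$ satisfying \eqref{small}, smooth away from the origin, such that every admissible solution obeys
\[
|\nabla u(t)|(B_r)=\infty\qquad\text{for all }\ t>0\ \text{ and }\ r>0.
\]
In particular, $\curl u(t)\notin\Ha$ for every $t>0$.
\item[(iii)] For $\omega_0$ in a residual subset of $\Ha$, every admissible solution obeys $|\nabla u(t)|(\R^2)=\infty$, and hence $\curl u(t)\notin\Ha$, for every $t>0$.
\end{enumerate}
\end{theorem*}

\begin{remark}
The condition on $\Lambda$ is sharp. For smooth solutions, the $L\log L$ inequality for singular integrals and the conservation laws give
\[
|\nabla u(t)|_{L^1(B_1)}\le C\Big(1+\int|\omega_0|\log(e+|\omega_0|)\,dx\Big),
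\]
and this bound passes to limits of mollified data. So (i) and (ii) are false for $\Lambda(s)=\log(e+s)$.
\end{remark}

\begin{remark}
In (ii), the velocity starts in the DiPerna--Lions class and immediately leaves even Ambrosio's class. We make no claim about weak solutions that violate the energy inequality.
\end{remark}

\subsection{Sketch of the Proof}

The proof has three parts.

\textbullet\ \textit{Measuring the norm with radial logarithms:}
The starting point of \cite{SK} is that a radial profile of large height, spread over correspondingly many dyadic scales, is only $O(1)$ in $BMO$. The data there are small only because they are radial. By duality, a vorticity is large in $\Ha$ if it pairs strongly with such profiles. A vortex of circulation $\Gamma$ which is isolated over $n$ dyadic scales costs about $|\Gamma|n$. Therefore a cluster of vortices costs $|\sum\Gamma_j|$ on each scale on which it looks like one radial vortex, and $\sum|\Gamma_j|$ on each scale on which it is resolved (Section \ref{SecHardy}).

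\textbullet\ \textit{Ill-posedness mechanism:}
In \cite{SK}, a hyperbolic flow generated by the vorticity itself destroys the radial structure, and with it the smallness of the norm. A similar effect occurs for a cluster of $2m$ vortices with
\[
\Big|\sum\Gamma_j\Big|\le\sqrt{2m},\qquad\sum|\Gamma_j|\ge m.
\]
Initially the cluster has size $O(1)$, so on all larger scales it looks like a single radial vortex. The strain generated by the vortices then pulls the cluster apart, to size $\sqrt t$. Over a long enough range of scales, this multiplies the norm by about $\sqrt m$.

\textbullet\ \textit{A leading order model and a remainder estimate:}
The model is the point vortex system. Near each vortex, the velocity of the others is a translation, plus a hyperbolic flow, plus a remainder, as in Elgindi's decomposition \cite{E} used in \cite{SK}. The hyperbolic flow must separate the vortices without destroying their cores. For this we adapt two ideas of Zbarsky \cite{Zb}: the energy keeps most of each core concentrated, and the rotation of the core cancels the hyperbolic term in suitably corrected moments. Possible instabilities of the model are removed by choosing the initial centers with Wa\.zewski's principle \cite{Wa}, which Choi \cite{Ch} uses in a similar spirit. The resulting estimates are robust enough to nest infinitely many clusters at one point.

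\subsection{Notation}

We identify $\R^2$ with $\C$, so that $K(z)=i/(2\pi\bar z)$. We write $B(x,r)$ for open discs and $B_r=B(0,r)$. A function is \emph{symmetric} if it is invariant under $x\mapsto e^{2\pi i/3}x$. An atom is a mean zero function supported in a disc $B$ and bounded by $1/|B|$, and $|\cdot|_{\Ha}$ is the atomic norm. Absolute constants are denoted by $C_*$. In Sections \ref{SecModelEst}--\ref{SecCenters}, the constants $c$, $C$ and those in $\lesssim$ and $O(\cdot)$ depend only on the integer $m$. Throughout, $\tau=1+t$.

\subsection{Organization}

Section \ref{SecPrelim} collects preliminary results, and Section \ref{SecHardy} estimates the norms of concentrated vortices. The leading order model is introduced in Section \ref{SecModel} and studied in Section \ref{SecModelEst}. Section \ref{SecRem} contains the remainder estimate, and in Section \ref{SecCenters} we choose the initial centers. The theorem is proved in Section \ref{SecMain}.

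\section{Preliminary Results}\label{SecPrelim}

We use the following standard facts \cite[Chapter III]{St}. Mean zero functions in $C_c^\infty$ are dense in $\Ha$, and
\begin{equation}\label{CZ}
|\nabla K*f|_{L^1}+|K*f|_{L^2}\le C_*|f|_{\Ha}.
\end{equation}
For $\omega_0\in C_c^\infty$, equation \eqref{Euler} has a unique global smooth solution, whose flow map depends continuously on the datum \cite{MB}. If $\omega_0$ has mean zero, then $u\in C^1([0,T];H^3)$ for every $T$. We also need the relative energy inequality.

\begin{proposition}[{\cite[Section 4.4]{Li}}]\label{RelEn}
Let $u$ be an admissible solution. Let $U\in C^1([0,T];H^3)$ be divergence free and solve $\partial_tU+U\cdot\nabla U+\nabla P=f$ with $f\in L^1(0,T;L^2)$. Then for $0\le t\le T$,
\[
|u(t)-U(t)|_{L^2}\le\Big(|u(0)-U(0)|_{L^2}+\int_0^t|f|_{L^2}\Big)\exp\int_0^t|\nabla U|_{L^\infty}.
\]
\end{proposition}

The next lemma, due to Elgindi and Jeong \cite{EJ}, says that a symmetric vorticity creates no hyperbolic flow at the origin.

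\begin{lemma}\label{Sym}
Let $\Theta$ be bounded, compactly supported, and symmetric. Then $|K*\Theta(x)|\le C_*|\Theta|_{L^\infty}|x|$. If in addition $\Theta=0$ on $B_R$, then $|\nabla K*\Theta(x)|\le C_*|\Theta|_{L^\infty}|x|/R$ for $|x|\le R/2$.
\end{lemma}

\begin{proof}
Averaging over the three rotations of $y$ gives
\[
\overline{K*\Theta}(x)=\frac1{2\pi i}\int\frac{x^2}{x^3-y^3}\,\Theta(y)\,dy.
\]
By scaling, the $L^1(dy)$ norm of this kernel is $C_*|x|$. For $|y|\ge2|x|$, its $x$-derivative is at most $C_*|x||y|^{-3}$.
\end{proof}

The last lemma compares the velocity of a vortex with that of a point vortex.

\begin{lemma}\label{Self}
Let $\rho$ be a bounded, compactly supported probability density, and set $M_p=\int|y|^p\rho\,dy$. If $f$ is a real homogeneous polynomial of degree $d\ge4$, then
\[
\Big|\int\nabla f\cdot(K*\rho-K)\,\rho\,dy\Big|\le C_d\,\max_{|y|=1}|f|\;M_1M_{d-3}.
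\]
For $f=|y|^2$, the left side vanishes.
\end{lemma}

\begin{proof}
Let $h(y,y')=\frac12K(y-y')\cdot(\nabla f(y)-\nabla f(y'))$. Since $K$ is odd, the integral equals
\[
\iint\big(h(y,y')-h(y,0)-h(0,y')\big)\rho(y)\rho(y')\,dy\,dy'.
\]
For $f=|y|^2$ we have $h=0$. Otherwise normalize $\max_{|y|=1}|f|=1$, so that $|h|\le C_d(|y|+|y'|)^{d-2}$. Since $h$ is symmetric in its two arguments, it suffices to bound the bracket by $C_d|y'||y|^{d-3}$ for $|y'|\le|y|$. This is immediate if $|y'|\ge|y|/2$. If $|y'|\le|y|/2$, it follows from $|\nabla_{y'}h|\le C_d|y|^{d-3}$ and $|h(0,y')|\le C_d|y'|^{d-2}$.
\end{proof}

\section{Hardy Space using Concentrated Vortices}\label{SecHardy}

We need an upper bound for the data and a lower bound for the solution.

\begin{lemma}\label{Upper}
Let $p_1,p_2$ be probability densities supported in discs $D_1\subset D_2$ of radii $r_1\le r_2$, with $p_i\le Nr_i^{-2}$. Then
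\[
|p_1-p_2|_{\Ha}\le C_*N\big(1+\log(r_2/r_1)\big).
\]
\end{lemma}

\begin{proof}
Let $\chi_i$ be the normalized indicator function of the disc concentric with $D_1$ of radius $2^ir_1$. Let $n$ be the first index for which this disc contains $D_2$, so that $2^nr_1\le4r_2$. Each of $p_1-\chi_0$, $\chi_i-\chi_{i+1}$, and $\chi_n-p_2$ is an atom multiplied by at most $C_*N$. Summing gives the result.
\end{proof}

\begin{lemma}\label{Lower}
Let $u\in C^1$ and $\omega=\curl u$. For $0<r_1<r_2$,
\[
\int_{B(x_0,r_2)}|\nabla u|\,dx\ge\int_{r_1}^{r_2}\Big|\int_{B(x_0,r)}\omega\,dx\Big|\,\frac{dr}r.
\]
\end{lemma}

\begin{proof}
In polar coordinates around $x_0$,
\[
\int_{B(x_0,r)}\omega\,dx=r\int_0^{2\pi}u\cdot e_\theta\,d\theta=-r\int_0^{2\pi}\partial_\theta u\cdot e_r\,d\theta.
\]
The right side is at most $r^2\int_0^{2\pi}|\nabla u|\,d\theta$ in absolute value. Divide by $r$ and integrate.
\end{proof}

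\begin{remark}
Without the absolute value, the right side in Lemma \ref{Lower} is the pairing of $\omega$ with a truncated radial logarithm. Thus the lemma is the dual form of the $BMO$ bound for radial profiles in \cite[Section 3]{SK}.
\end{remark}

\section{Leading Order Model}\label{SecModel}

Fix a positive multiple $m$ of $3$, and let $q=(m-\sqrt{2m-1})/(m-1)\in(0,1)$. This number solves
\begin{equation}\label{qeq}
(m-1)(1+q^2)=2mq,\qquad\text{that is,}\qquad m(1-q)^2=1+q^2.
\end{equation}
Set $\Gamma_j=1$ for $1\le j\le m$ and $\Gamma_j=-q$ for $m<j\le2m$. By \eqref{qeq},
\begin{equation}\label{Gam}
0<\sum_j\Gamma_j\le\sqrt{2m},\qquad m\le\sum_j|\Gamma_j|\le2m,\qquad\sum_{j\ne l}\Gamma_j\Gamma_l=0.
\end{equation}
The leading order model is the point vortex system for $X=(x_1,\dots,x_{2m})\in\C^{2m}$:
\begin{equation}\label{Model}
\dot X=V(X),\qquad V_j(X)=\sum_{l\ne j}\Gamma_lK(x_j-x_l).
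\end{equation}
Note that $V(zX)=V(X)/\bar z$ for $z\in\C\setminus\{0\}$. Self-similar motions of two rings of vortices are classical \cite{NS,Ko}. We include the computation that we need.

\begin{lemma}\label{SelfSim}
There are $\mu\in\C$ with $\re\mu=\frac12$ and a configuration of distinct nonzero points
\[
a_j=z_1e^{2\pi ij/m},\qquad a_{m+j}=z_2e^{2\pi ij/m}\qquad(1\le j\le m),
\]
such that $V(a)=\mu a$. Consequently $X(t)=\tau^\mu a$ solves \eqref{Model}.
\end{lemma}

\begin{proof}
Take $z_1>0$ and $z_2=q^{-1/2}e^{-i\pi/(2m)}z_1$, and put $w=(z_2/z_1)^m=-iq^{-m/2}$. By rotation, it suffices to consider $a_m=z_1$ and $a_{2m}=z_2$. We use
\[
\sum_{j=1}^{m-1}\frac1{1-e^{2\pi ij/m}}=\frac{m-1}2,\qquad\sum_{j=1}^m\frac z{z-z'e^{2\pi ij/m}}=\frac{mz^m}{z^m-z'^m}.
\]
Since $|z_2|^2=z_1^2/q$, these give
\[
\overline{V_m(a)/z_1}=\frac1{2\pi iz_1^2}\Big(\frac{m-1}2-\frac{qm}{1-w}\Big),\qquad
\overline{V_{2m}(a)/z_2}=\frac q{2\pi iz_1^2}\Big(m-\frac{q(m-1)}2-\frac m{1-w}\Big).
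\]
The two expressions agree by \eqref{qeq}. Their real part is $qm|w|/(2\pi z_1^2(1+|w|^2))$, which equals $\frac12$ for a suitable $z_1$.
\end{proof}

\section{Leading Order Model Main Estimates}\label{SecModelEst}

In this section we study approximate solutions of \eqref{Model} near $\tau^\mu a$. Let $\V\subset\C^{2m}$ be the subspace of configurations in which shifting the index cyclically by $m/3$ within each ring multiplies the entry by $e^{2\pi i/3}$. Then $a\in\V$, and $V$ maps a neighborhood of $a$ in $\V$ into $\V$. Let $A=DV(a)-\mu$, regarded as a real linear map of $\V$.

Choose $\gamma\in(0,\frac1{40m})$ which is not the real part of an eigenvalue of $A$. There are an $A$-invariant splitting $\V=\V_+\oplus\V_-$, an inner product making it orthogonal, and $c_0>0$, such that
\begin{equation}\label{hyp}
\pm\langle(A-\gamma)\zeta,\zeta\rangle\ge c_0|\zeta|^2\qquad\text{for }\zeta\in\V_\pm.
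\end{equation}
Given $T\ge1$, $0<\eta<1$, and a $C^1$ path $X:[0,\infty)\to\V$, we define $\zeta=\zeta_++\zeta_-$ by
\begin{equation}\label{zeta}
X(t)=\tau^\mu\big(a+b(t)\zeta(t)\big),\qquad b(t)=\eta\Big(\frac\tau{1+T}\Big)^\gamma.
\end{equation}

\begin{proposition}\label{Box}
There are $\eta,\vartheta,c_1>0$ and $L\ge1$, depending only on $m$, such that the following holds at each time $t\le T$ at which $|\zeta_+|\le1$ and $|\zeta_-|\le1$.
\begin{enumerate}
\item[(a)] The discs $B(x_j,2c_1\sqrt\tau)$ are disjoint and contained in $B_{L\sqrt\tau}\setminus\{0\}$.
\item[(b)] Suppose that $\sqrt\tau\,|\dot X-V(X)|\le\vartheta b$. If $|\zeta_+|=1$, then $\frac d{dt}|\zeta_+|>0$. If $|\zeta_-|=1$, then $\frac d{dt}|\zeta_-|<0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $b\le\eta$, part (a) holds for small $\eta$. For (b), we have $V(X)=\tau^{\mu-1}V(a+b\zeta)$ and $\tau\dot b=\gamma b$. Taylor expansion at $a$ gives
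\[
\tau\dot\zeta=(A-\gamma)\zeta+O(\eta)+b^{-1}\tau^{1-\mu}\big(\dot X-V(X)\big).
\]
For small $\eta$ and $\vartheta$, the last two terms together have norm at most $c_0/2$. The claim follows from \eqref{hyp}.
\end{proof}

From now on $\eta$ is fixed by this proposition.

\section{Remainder Estimate}\label{SecRem}

We now replace the point vortices by smooth ones. For small $\alpha>0$, set
\[
\eps=e^{-1/\alpha},\qquad T=\eps^{-m},\qquad\sigma=\eps^{1/20}.
\]
Fix once and for all a radial probability density $\rho\in C_c^\infty(B_1)$. Given $B\ge1$ and $D\ge1$, let $\Theta_0\in C_c^\infty$ be symmetric with
\begin{equation}\label{outer}
|\Theta_0|_{L^\infty}\le B/T,\qquad\Theta_0=0\ \text{ on }B_{D\sqrt T}.
\end{equation}
For $X^0\in\V$, let $\omega$ be the smooth solution of \eqref{Euler} with datum
\begin{equation}\label{data}
\omega_0=\Theta_0+\sum_j\Gamma_j\,\eps^{-2}\rho\Big(\frac{x-x_j^0}\eps\Big).
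\end{equation}
Transporting each piece by the flow, we write $\omega=\Theta+\sum_j\Gamma_j\rho_j$. Each $\rho_j(t)$ is a probability density with $\rho_j\lesssim\eps^{-2}$. Let $x_j(t)=\int x\rho_j\,dx$ be its center. By uniqueness, $\Theta(t)$ is symmetric and $X(t)\in\V$. We define $\zeta$ by \eqref{zeta}.

Throughout this section we assume that, on an interval $[0,t_1]\subset[0,T]$,
\begin{equation}\label{Boot}
|\zeta_+|\le1,\qquad|\zeta_-|\le1,\qquad\supp\rho_j\subset\overline{B(x_j,\sigma\sqrt\tau)}\quad\text{for all }j.
\end{equation}
We take $D$ large depending on $m$ and $B$, and $\alpha$ small depending on $m$. All estimates below hold on $[0,t_1]$. The goal is to improve the last condition in \eqref{Boot}.

\begin{lemma}\label{OuterLem}
We have $\Theta(t)=0$ on $B_{2L\sqrt{2T}}$. The field $G=K*\Theta$ satisfies $G(t,0)=0$, and $|\nabla G|\le g$ on $B_{L\sqrt{2T}}$, where $g=Ce^{CB}/(DT)$.
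\end{lemma}

\begin{proof}
By Proposition \ref{Box}(a), all the $\rho_j$ are supported in $B_{L\sqrt{2T}}$. For $|x|\ge2L\sqrt{2T}$, Lemma \ref{Sym} gives
\[
|u(x)|\lesssim B|x|/T+1/|x|\lesssim B|x|/T.
\]
Hence the particles carrying $\Theta$ stay outside the disc of radius $e^{-CB}D\sqrt T$, provided $D$ is so large that this radius exceeds $2L\sqrt{2T}$. The bounds on $G$ follow from Lemma \ref{Sym}.
\end{proof}

Set $\ell(t)=\sigma/\tau+g$. For $D$ large and $\alpha$ small,
\begin{equation}\label{ell}
\int_0^T\ell\,dt\le1,\qquad\tau\ell\le1\ \text{ on }[0,T].
\end{equation}
Fix an index $j$. We use the coordinate $y=x-x_j(t)$, and we write $M_p=\int|y|^p\rho_j\,dy$. Note that $\int y\rho_j\,dy=0$.

\begin{lemma}[Decomposition of the velocity]\label{Decomp}
We have $|\dot X-V(X)|\lesssim\ell\sqrt\tau$. For $|y|\le\sigma\sqrt\tau$,
\begin{equation}\label{dec}
u-\dot x_j=\Gamma_jK*\rho_j+s\bar y+e(y),\qquad s(t)=-\frac i{2\pi}\sum_{l\ne j}\frac{\Gamma_l}{(\bar x_j-\bar x_l)^2},
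\end{equation}
where
\begin{equation}\label{sbd}
|s|\lesssim\tau^{-1},\qquad|\dot s|\lesssim\tau^{-2},\qquad|e(y)|\lesssim\ell\,(|y|+M_1).
\end{equation}
\end{lemma}

\begin{proof}
Let $F=G+\sum_{l\ne j}\Gamma_lK*\rho_l$. Since $K$ is odd, $\dot x_j=\int F\rho_j\,dy$. The supports of different vortices are at distance at least $c_1\sqrt\tau$. So the mean value theorem and Lemma \ref{OuterLem} give, for $|y|\le\sigma\sqrt\tau$,
\[
|F-V_j(X)|\lesssim\ell\sqrt\tau,\qquad|\nabla_y(F-s\bar y)|\lesssim\ell.
\]
The first bound proves the estimate for $\dot X$. It follows that $|\dot X|\lesssim\tau^{-1/2}$, which gives the bounds on $s$. Since $\int y'\rho_j\,dy'=0$, we have
\[
e(y)=\int\big[(F(y)-s\bar y)-(F(y')-s\bar y')\big]\rho_j(y')\,dy',
\]
and the second bound gives the estimate for $e$.
\end{proof}

The term $s\bar y$ is the hyperbolic flow, and it plays the role of the operator $L_{12}$ in \cite{E,SK}. A direct Gronwall argument would let it enlarge the core by a factor $\tau^C$, which is too much. The next two lemmas remove this loss.

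\begin{lemma}[Energy]\label{Energy}
We have $M_1^2\lesssim\eps+\alpha M_2$.
\end{lemma}

\begin{proof}
Let $\omega^{in}=\sum_l\Gamma_l\rho_l$ and $\mathcal E=\iint\log|x-x'|\,\omega^{in}(x)\omega^{in}(x')\,dx\,dx'$. The function $\omega^{in}$ is transported by $K*\omega^{in}+G$, and the first of these fields does not change $\mathcal E$. Hence
\[
|\dot{\mathcal E}|=\Big|\iint\frac{(x-x')\cdot(G(x)-G(x'))}{|x-x'|^2}\,\omega^{in}(x)\omega^{in}(x')\,dx\,dx'\Big|\lesssim g,
\]
and so $\mathcal E(t)-\mathcal E(0)=O(1)$. If $x$ and $x'$ belong to different vortices, then $\log|x-x'|=\frac12\log\tau+O(1)$. By the last identity in \eqref{Gam}, these pairs contribute $O(1)$ to $\mathcal E$. Therefore
\[
\sum_l\Gamma_l^2\iint\log\frac{|x-x'|}\eps\,\rho_l(x)\rho_l(x')\,dx\,dx'=O(1),
\]
because this is true at $t=0$. The negative part of the logarithm contributes $O(1)$, since $\rho_l\lesssim\eps^{-2}$. So the positive part contributes $O(1)$ for each $l$. It follows that the set $\{|y-y'|>\sqrt\eps\}$ has $\rho_j\otimes\rho_j$-measure $O(\alpha)$. By Jensen's and Cauchy's inequalities,
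\[
M_1\le\iint|y-y'|\rho_j(y)\rho_j(y')\,dy\,dy'\le\sqrt\eps+C\sqrt{\alpha M_2}.\qedhere
\]
\end{proof}

We now correct the moments so that the rotation of the vortex cancels the hyperbolic term. For integers $1\le k\le k_0:=18m+45$, let
\[
\varphi_k(t,y)=|y|^{2k}\big(1+k\re(\beta y^2)\big),\qquad\beta(t)=\frac{2\pi i\,\bar s(t)}{\Gamma_j}.
\]
For $|y|\le\sigma\sqrt\tau$ we have $|\beta y^2|\lesssim\sigma^2$. Hence $\frac12|y|^{2k}\le\varphi_k\le2|y|^{2k}$ and $|\nabla\varphi_k|\lesssim|y|^{2k-1}$ there. Since $K(y)\cdot\nabla=(2\pi|y|^2)^{-1}\partial_\theta$,
\[
\Gamma_jK(y)\cdot\nabla\varphi_k=-2k|y|^{2k-2}\re(\bar sy^2)=-s\bar y\cdot\nabla|y|^{2k}.
\]
Together with \eqref{sbd}, this gives the key cancellation
\begin{equation}\label{cancel}
\big|\partial_t\varphi_k+(\Gamma_jK(y)+s\bar y)\cdot\nabla\varphi_k\big|\lesssim\tau^{-2}|y|^{2k+2}\lesssim\ell|y|^{2k}\qquad\text{for }0<|y|\le\sigma\sqrt\tau.
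\end{equation}

\begin{lemma}[Moments]\label{Moments}
We have $M_2\lesssim\eps^{2/3}$ and $M_{2k_0}\lesssim(\eps^{1/9}\tau^{1/3})^{2k_0}$.
\end{lemma}

\begin{proof}
Let $P_k=\int\varphi_k\rho_j\,dy$, which is comparable to $M_{2k}$. By \eqref{dec},
\[
\dot P_k=\int\big(\partial_t\varphi_k+(\Gamma_jK+s\bar y)\cdot\nabla\varphi_k\big)\rho_j+\int e\cdot\nabla\varphi_k\,\rho_j+\Gamma_j\int\nabla\varphi_k\cdot(K*\rho_j-K)\rho_j.
\]
The first two integrals are $O(\ell P_k)$, by \eqref{cancel}, \eqref{sbd}, and $M_1M_{2k-1}\le M_{2k}$. In the third, we apply Lemma \ref{Self} to the two homogeneous parts of $\varphi_k$, using $|\beta|\lesssim\tau^{-1}$.

For $k=1$, the part $|y|^2$ contributes nothing. By Lemma \ref{Energy},
\[
\dot P_1\lesssim\ell P_1+\frac{M_1^2}\tau\lesssim\Big(\ell+\frac\alpha\tau\Big)P_1+\frac\eps\tau.
\]
We have $P_1(0)\lesssim\eps^2$ and $\alpha\log(1+T)\le m+1$. Gronwall's inequality and \eqref{ell} give $P_1\lesssim\eps/\alpha\lesssim\eps^{2/3}$. In particular, $M_1\lesssim\eps^{1/3}$.

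For $k=k_0$, we use $M_{2k-1}\le\tau M_{2k-3}$ and H\"older's inequality to get
\[
\dot P_k\lesssim\ell P_k+M_1M_{2k-3}+\tau^{-1}M_1M_{2k-1}\lesssim\ell P_k+\eps^{1/3}P_k^{1-3/(2k)}.
\]
Thus $Q=P_k^{3/(2k)}$ satisfies $\dot Q\lesssim\ell Q+\eps^{1/3}$ and $Q(0)\lesssim\eps^3$. Hence $Q\lesssim\eps^{1/3}\tau$.
\end{proof}

\begin{proposition}\label{Support}
On $[0,t_1]$ we have $\supp\rho_j\subset B(x_j,\frac12\sigma\sqrt\tau)$ for all $j$.
\end{proposition}

\begin{proof}
Let $r(t)=\eps^{1/12}\sqrt\tau$. By Lemma \ref{Moments}, the mass of $\rho_j$ in $\{|y'|>r/2\}$ is $O(\eps^{k_0/18})$. We claim that, for $|y|\ge r$,
\begin{equation}\label{far}
|K*\rho_j(y)-K(y)|\lesssim M_1|y|^{-2}+\eps^{k_0/36-1}.
\end{equation}
Write the left side as $|\int(K(y-y')-K(y))\rho_j(y')\,dy'|$. The region $|y'|\le|y|/2$ contributes $O(M_1|y|^{-2})$ by the mean value theorem. In the remaining region, the term $K(y)$ contributes $O(M_1|y|^{-2})$ by Markov's inequality. For the term $K(y-y')$ we use $\big||K|*f\big|_{L^\infty}\le C_*|f|_{L^1}^{1/2}|f|_{L^\infty}^{1/2}$. This proves \eqref{far}.

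Now follow a particle $y(t)$ in the support of $\rho_j$. While $|y|\ge r$, we have $M_1\lesssim|y|$. So \eqref{dec}, \eqref{sbd}, \eqref{cancel}, and \eqref{far} give
\[
\frac d{dt}\varphi_1(t,y(t))\lesssim\ell\varphi_1+\frac{M_1}r+\sqrt T\,\eps^{k_0/36-1}\lesssim\ell\varphi_1+\eps^{1/4},
\]
where we used $k_0/36-1-m/2=1/4$. Initially $|y|\le\eps<r(0)$. If $|y(t)|>r(t)$, we integrate from the last earlier time at which $|y|=r$ and use \eqref{ell}. In all cases,
\[
|y(t)|^2\lesssim r(t)^2+\eps^{1/4}t\lesssim\eps^{1/6}\tau.
\]
Since $\sigma^2=\eps^{1/10}$, the result follows for small $\alpha$.
\end{proof}

\section{Choice of the Initial Centers}\label{SecCenters}

We now close the argument and obtain the growth of the velocity gradient.

\begin{proposition}\label{Growth}
Given $m$ and $B$, there are $D$ and $\alpha_0$ with the following property. For $\alpha<\alpha_0$ and every symmetric $\Theta_0\in C_c^\infty$ satisfying \eqref{outer}, there is $X^0\in\V$ such that the discs $\overline{B(x_j^0,\eps)}$ are disjoint and lie in $B_L\setminus\{0\}$, and the solution with datum \eqref{data} satisfies
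\begin{equation}\label{grow}
\int_{B_{L\sqrt{2T}}}|\nabla u(t)|\,dx\ge\frac m{10}\log T\qquad\text{for }\sqrt T\le t\le T.
\end{equation}
\end{proposition}

\begin{proof}
We consider $X^0=a+b(0)\zeta^0$, with $\zeta^0$ in the closed unit ball of $\V_+$.

\textit{Step 1: the equation for the centers.} On $[0,T]$ we have $b\ge\frac\eta2\eps^{1/40}$, because $m\gamma<\frac1{40}$. We also have $b\ge\eta\tau/(2T)$, because $\gamma<1$. As long as \eqref{Boot} holds, Lemma \ref{Decomp} gives
\[
\sqrt\tau\,|\dot X-V(X)|\lesssim\sigma+g\tau\lesssim(\eps^{1/40}+gT)\,b.
\]
For $D$ large and $\alpha$ small, Proposition \ref{Box}(b) therefore applies.

\textit{Step 2: only $\zeta_+$ can escape.} We claim that if $|\zeta_+|\le1$ on $[0,t_1]\subset[0,T]$, then \eqref{Boot} holds on $[0,t_1]$. It holds at $t=0$. Let $[0,t_2]\subset[0,t_1]$ be the largest interval on which it holds. By Proposition \ref{Support}, the condition on the supports is strict at $t_2$. Also $|\zeta_-(t_2)|<1$, since $\zeta_-(0)=0$ and $|\zeta_-|$ has negative derivative whenever it equals $1$. By continuity, $t_2=t_1$.

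\textit{Step 3: the choice of $\zeta^0$.} We claim that $|\zeta_+|\le1$ on $[0,T]$ for some $\zeta^0$. This is clear if $\V_+=\{0\}$. Otherwise, suppose that the claim fails. Then for each $\zeta^0$ there is a first time $t_*<T$ at which $|\zeta_+|=1$. By Steps 1 and 2, $\frac d{dt}|\zeta_+|>0$ at $t_*$. Since $\zeta$ is continuous in $(t,\zeta^0)$, the time $t_*$ is continuous in $\zeta^0$. Then $\zeta^0\mapsto\zeta_+(t_*)$ is a retraction of the closed unit ball onto its boundary, which is impossible.

\textit{Step 4: the lower bound.} For this $\zeta^0$, \eqref{Boot} holds on $[0,T]$. The discs $B(x_j,c_1\sqrt\tau)$ are disjoint and lie in $B_{L\sqrt{2T}}$, and $\omega=\Gamma_j\rho_j$ in the $j$-th disc. By Lemma \ref{Moments}, at least half of the mass of $\rho_j$ lies in $B(x_j,1)$. For $t\ge\sqrt T$, Lemma \ref{Lower} with $r_1=1$ and $r_2=c_1\sqrt\tau$ gives
\[
\int_{B_{L\sqrt{2T}}}|\nabla u(t)|\,dx\ge\sum_j\frac{|\Gamma_j|}2\log(c_1\sqrt\tau)\ge\frac m2\Big(\frac14\log T-C\Big).
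\]
This implies \eqref{grow} for small $\alpha$.
\end{proof}

\section{Main Result}\label{SecMain}

In this section we prove the theorem of Subsection \ref{SubMain}. We first rescale Proposition \ref{Growth} into a statement that can be iterated.

\begin{proposition}\label{Step}
Let $\delta$ and $\Lambda$ be as in the theorem, and let $\Theta\in C_c^\infty(\R^2\setminus\{0\})$ be symmetric. There is a symmetric, mean zero $f\in C_c^\infty(B_\delta\setminus\{0\})$, with support disjoint from that of $\Theta$, such that
\[
|f|_{\Ha}+\int|f|\,\Lambda(|f|)\,dx\le\delta,
\]
and the smooth solution with datum $\Theta+f$ satisfies $|\nabla u(t)|_{L^1(B_\delta)}\ge1/\delta$ for $\delta\le t\le1/\delta$.
\end{proposition}

\begin{proof}
Choose $d\in(0,\delta/2)$ with $\Theta=0$ on $B_{2d}$. Let $\chi\le d^{-2}$ be a smooth radial probability density supported in $\{d<|x|<2d\}$. Let $C_1$ be an absolute constant to be fixed below, and choose $m$ with $\delta\sqrt m/(10C_1)\ge1/\delta$. With $\alpha$ still to be chosen, set
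\[
\kappa=\frac\delta{C_1\sqrt m\,\log T},\qquad\lambda=\Big(\frac\kappa{\delta T}\Big)^{1/2},\qquad\Gamma=\sum_j\Gamma_j,\qquad\Theta_0(x)=\frac1{\delta T}\,(\Theta-\kappa\Gamma\chi)(\lambda x).
\]
As $\alpha\to0$, we have $\kappa\to0$ and $\lambda\sqrt T\to0$. So for small $\alpha$, \eqref{outer} holds with $B=(|\Theta|_{L^\infty}+1)/\delta$ and with the $D$ of Proposition \ref{Growth}. Let $\omega$ be the solution given by that proposition. Then $\delta T\,\omega(\delta Tt,x/\lambda)$ solves \eqref{Euler} with datum $\Theta+f$, where
\[
f=\kappa\sum_j\Gamma_jp_j-\kappa\Gamma\chi,\qquad p_j(x)=(\lambda\eps)^{-2}\rho\Big(\frac{x-\lambda x_j^0}{\lambda\eps}\Big).
\]
This function is symmetric and has mean zero. The $p_j$ are supported in $B_{L\lambda}\setminus\{0\}$, and $L\lambda<d$ for small $\alpha$. So $f$ has the stated support.

\textit{The Hardy norm.} Let $p_0$ be the normalized indicator function of $B_{L\lambda}$. Then
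\[
f=\kappa\sum_j\Gamma_j(p_j-p_0)+\kappa\Gamma(p_0-\chi).
\]
By Lemma \ref{Upper} and \eqref{Gam},
\[
|f|_{\Ha}\le C_*\kappa\Big[m\Big(1+\log\frac L\eps\Big)+\sqrt m\Big(1+\log\frac{2d}{L\lambda}\Big)\Big].
\]
Here $m\log(1/\eps)=\log T$, and $\log(1/\lambda)=(\frac12+o(1))\log T$ as $\alpha\to0$. So the bracket is at most $2\sqrt m\log T$ for small $\alpha$. Taking $C_1=4C_*$, we get $|f|_{\Ha}\le\delta/2$.

\textit{The Orlicz bound.} We have $|f|_{L^1}\le4m\kappa\le4C_1^{-1}\alpha$ and $|f|_{L^\infty}\le C_*\eps^{-m-2}$ for small $\alpha$. Since $\Lambda(s)=o(\log s)$,
\[
\int|f|\,\Lambda(|f|)\,dx\le4C_1^{-1}\alpha\,\Lambda\big(C_*e^{(m+2)/\alpha}\big)\to0\qquad\text{as }\alpha\to0.
\]

\textit{The lower bound.} The rescaling multiplies the $L^1$ norm of $\nabla u$ by $\delta T\lambda^2=\kappa$. By \eqref{grow}, the rescaled solution satisfies
\[
\int_{B_{L\lambda\sqrt{2T}}}|\nabla u(t)|\,dx\ge\frac{\kappa m}{10}\log T=\frac{\delta\sqrt m}{10C_1}\ge\frac1\delta\qquad\text{for }\frac1{\delta\sqrt T}\le t\le\frac1\delta.
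\]
For small $\alpha$, this disc lies in $B_\delta$ and this interval contains $[\delta,1/\delta]$.
\end{proof}

\begin{proof}[Proof of the Theorem]
Part (i) is Proposition \ref{Step} with $\Theta=0$. For the other parts, we use that total variation is lower semicontinuous. Hence, for every open set $O$ and every $N$, the set
\[
\mathcal C(O,N)=\{w\in L^2(\R^2;\R^2):|\nabla w|(O)\le N\}
\]
is closed in $L^2$. We also note that, by \eqref{CZ}, a divergence free $w\in L^2$ with $\curl w\in\Ha$ has $\nabla w\in L^1$.

\textit{Part (ii).} We construct $f_n$ and $r_n>0$ by induction. Given $f_k$ and $r_k$ for $k<n$, choose $\delta_n>0$ with
\[
\delta_n\le2^{-n}\delta,\qquad C_*\delta_n\le2^{-n}r_k\quad\text{for all }k<n,
\]
where $C_*$ is the constant in \eqref{CZ}. Let $f_n$ be given by Proposition \ref{Step}, applied with $\delta_n$ and $\Theta=f_1+\dots+f_{n-1}$. Let $u^n$ be the smooth solution with initial vorticity $f_1+\dots+f_n$.

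Since $\delta_n<1/n$, the compact set $\{u^n(t):1/n\le t\le n\}\subset L^2$ is disjoint from $\mathcal C(B_{1/n},n)$. So these two sets are at positive distance. By Proposition \ref{RelEn}, there is $r_n>0$ such that every admissible solution with $|u(0)-u^n(0)|_{L^2}\le r_n$ satisfies
\begin{equation}\label{final}
|\nabla u(t)|(B_{1/n})>n\qquad\text{for }1/n\le t\le n.
\end{equation}
This completes the induction.

Let $\omega_0=\sum_nf_n$. The supports of the $f_n$ are disjoint and shrink to the origin. So $\omega_0$ is smooth away from the origin and satisfies \eqref{small}. By \eqref{CZ}, for every $n$,
\[
|K*\omega_0-u^n(0)|_{L^2}\le\sum_{k>n}C_*\delta_k\le r_n.
\]
Thus every admissible solution with initial vorticity $\omega_0$ satisfies \eqref{final} for every $n$. Fixing $t,r>0$ and letting $n\to\infty$, we obtain $|\nabla u(t)|(B_r)=\infty$.

\textit{Part (iii).} Let $\mathcal O_n$ be the set of $\omega_0\in\Ha$ for which every admissible solution satisfies $|\nabla u(t)|(\R^2)>n$ on $[1/n,n]$. It suffices to show that the interior of each $\mathcal O_n$ is dense.

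Let $W$ be a smooth solution with mean zero initial vorticity in $C_c^\infty$. Such data are dense in $\Ha$. On $[0,n]$, the vorticity of $W$ has mean zero and is uniformly bounded with uniformly bounded support. So $N=n+\sup_{t\le n}|\nabla W(t)|_{L^1}$ is finite. Let $v$ be the solution from (i), with any $\delta<1/N$. Let $d_0>0$ be the $L^2$ distance from $\{v(t):1/n\le t\le n\}$ to the translation invariant set $\mathcal C(\R^2,N)$.

For $h\in\R^2$, put $v_h=v(t,\cdot-h)$. The field $U=W+v_h$ solves the Euler equation with force $W\cdot\nabla v_h+v_h\cdot\nabla W$. Since $W,v\in C([0,n];H^3)$, this force tends to $0$ in $L^\infty(0,n;L^2)$ as $|h|\to\infty$, while $|\nabla U|_{L^\infty}$ stays bounded. Fix $h$ large. By Proposition \ref{RelEn} and \eqref{CZ}, every admissible solution with initial vorticity close enough to $\curl U(0)$ in $\Ha$ satisfies $|u(t)-W(t)-v_h(t)|_{L^2}<d_0$ on $[0,n]$. Then, for $1/n\le t\le n$,
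\[
|\nabla(u-W)(t)|(\R^2)>N,\qquad\text{and so}\qquad|\nabla u(t)|(\R^2)>n.
\]
Hence $\curl U(0)$ is an interior point of $\mathcal O_n$. It lies within $\delta$ of $\curl W(0)$, and $\delta$ is arbitrarily small. This completes the proof.
\end{proof}

\end{document}
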